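\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cN}{\mathcal N}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\GG}{{}^{r\!}G}

\begin{document}

\title[P\'olya's conjecture for caps and hyperbolic balls]
{P\'olya's conjecture for spherical caps and hyperbolic balls via Gegenbauer functions of fractional degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which geodesic discs on the two-dimensional sphere satisfy P\'olya's conjecture. For both Dirichlet and Neumann conditions, it holds for all eigenvalues if and only if the disc is contained in a hemisphere. We also prove the Dirichlet conjecture for every geodesic ball in hyperbolic space of any dimension, in a stronger form where the eigenvalues are measured from the bottom of the spectrum of the whole space. The analysis rests on (i) a uniform bound for generalised Gegenbauer functions of fractional degree, obtained from a monotone auxiliary function and exact values at the equator, and (ii) lattice point estimates that lose nothing on the hemisphere. No step is computer-assisted.
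\end{abstract}
\maketitle

\section{Introduction}

Let $0<\lambda_1^D\le\lambda_2^D\le\cdots$ and $0=\lambda_1^N\le\lambda_2^N\le\cdots$ be the Dirichlet and Neumann eigenvalues of the Laplacian on a bounded $d$-dimensional domain $\Omega$. Let $\cN^D(\lambda)$ and $\cN^N(\lambda)$ count those not exceeding $\lambda$. P\'olya's conjecture \cite{Polya54,Polya61} states that the leading term of Weyl's law separates the two counting functions:
\begin{equation}\label{polya}
\cN^D(\lambda)\le C_d|\Omega|\lambda^{d/2}\le \cN^N(\lambda),\quad \lambda\ge0,\qquad C_d=\frac1{(4\pi)^{d/2}\Gamma(d/2+1)}.
\end{equation}
For $d=2$ this reads $\lambda_{k+1}^N\le 4\pi k/|\Omega|\le\lambda_k^D$ for all $k\ge1$. The conjecture was made for Euclidean domains, but Weyl's law has the same constant on every Riemannian manifold, and \eqref{polya} has been studied in each of the three geometries of constant curvature.
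\begin{itemize}
\item[(i)] In $\mathbb R^d$, it holds for tiling domains \cite{Polya61,Kellner}, and the Dirichlet inequality holds for certain products \cite{Laptev}. The ball remained open until Filonov, Levitin, Polterovich and Sher \cite{FLPS} proved the Dirichlet inequality in all dimensions and the Neumann inequality for the disc. The latter proof uses a computer on a bounded range of $\lambda$.
\item[(ii)] On the sphere $\Sp^d$, the positive results concern the hemisphere, whose spectrum is explicit, and domains such as wedges (see B\'erard and Besson \cite{BB}, and \cite{FS,FMS}). The hemisphere satisfies both inequalities when $d=2$, but violates the Dirichlet one when $d\ge3$ \cite{FMS}. Bounds for sums of eigenvalues on more general domains are given in \cite{Strichartz,IL}, and the lowest eigenvalues of caps are studied in \cite{LL}.
\item[(iii)] In hyperbolic space $\Hy^d$, Ilyin, Laptev and Weinmann \cite{ILW} proved a P\'olya-type inequality with a non-sharp constant, and gave numerical evidence for the sharp one on a particular domain.
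\end{itemize}

To our knowledge, \eqref{polya} has not been established for any geodesic ball in $\Sp^d$ or $\Hy^d$ other than a hemisphere. The case of $\Sp^2$ is delicate for a simple reason. On the hemisphere, $\lambda_{k+1}^N=2k=\lambda_k^D$ whenever $k=j(j+1)/2$. An argument that covers all smaller caps must therefore become exact, at arbitrarily high frequencies, as the radius tends to $\pi/2$.

In this paper, we overcome this difficulty with an idea of Liu, Wang and Li \cite{LWL}. They expressed Chebyshev coefficients exactly through generalised Gegenbauer functions of fractional degree (GGF-Fs). They then bounded these functions for every real degree by an auxiliary function of Sonin's type, which is largest at the centre of the interval and is given there by Gamma functions. The radial eigenfunctions of a cap are GGF-Fs, and the centre of the interval is the equator. Estimates of this kind are thus anchored exactly where P\'olya's inequalities are sharp. Our main contributions are as follows.
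\begin{itemize}
\item[(i)] A geodesic disc in $\Sp^2$ satisfies the Dirichlet inequality in \eqref{polya} if and only if its radius is at most $\pi/2$. The same is true of the Neumann inequality (Theorems \ref{thmD2}, \ref{thmN} and \ref{thmfail}).
\item[(ii)] Every geodesic ball $B\subset\Hy^d$, $d\ge2$, satisfies
\[
\cN^D(\lambda)\le C_d|B|\big(\lambda-(d-1)^2/4\big)_+^{d/2},
\]
and hence the Dirichlet inequality in \eqref{polya} (Theorem \ref{thmD}).
\item[(iii)] Both results come from one uniform bound for GGF-Fs (Theorem \ref{thmbound}), which gives one-sided estimates, without remainder, for the number of eigenvalues of each angular momentum (Theorem \ref{thmcount}).
\end{itemize}
The passage from phase functions to shifted lattice points follows \cite{FLPS}. The lattice estimates of that paper are not sufficient on $\Sp^2$, so we sharpen the Dirichlet one and prove a new Neumann one.

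Sections \ref{secG} and \ref{secP} contain the uniform bound and the counting formulas. We treat the Dirichlet problem in Section \ref{secD} and the Neumann problem in Section \ref{secN}. Section \ref{secF} deals with caps larger than a hemisphere and ends with some remarks.

\section{Gegenbauer functions of fractional degree on geodesic balls}\label{secG}

In this section, we identify the radial eigenfunctions, attach a complex solution to each of them, and bound its modulus.

\subsection{Separation of variables}
Let $d\ge2$, and put
\[
(\epsilon,s(r),r_*)=(1,\sin r,\pi/2)\ \text{ on }\Sp^d,\qquad (\epsilon,s(r),r_*)=(-1,\sinh r,\infty)\ \text{ on }\Hy^d .
\]
Then $(s')^2=1-\epsilon s^2$. Let $B_R$ be a geodesic ball of radius $R$. Until Section \ref{secF} we assume $R\le\pi/2$ on the sphere. Denote
\begin{equation}\label{kappa}
\kappa^2=\lambda+\epsilon(d-1)^2/4,\qquad \mu_l=l+d/2-1,\quad l=0,1,\dots
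\end{equation}
The spectrum of $\Hy^d$ begins at $(d-1)^2/4$, and $\lambda_1^D$ is strictly larger. We may therefore assume $\kappa>0$.

The product of $s^{-(d-1)/2}u(r)$ with a spherical harmonic of degree $l$ solves $-\Delta U=\lambda U$ if and only if
\begin{equation}\label{ode}
u''+\Big(q+\frac1{4s^2}\Big)u=0,\qquad q(r):=\kappa^2-\frac{\mu^2}{s(r)^2},
\end{equation}
with $\mu=\mu_l$. In the notation of \cite{LWL}, the right GGF-F is
\[
\GG_\nu^{(\alpha)}(x)={}_2F_1\Big(\!-\nu,\nu+2\alpha;\alpha+\frac12;\frac{1-x}2\Big).
\]
We also allow negative and complex $\nu$. The solution of \eqref{ode} that is regular at the centre is
\begin{equation}\label{reg}
u(r)=s(r)^{\mu+1/2}\,\GG_\nu^{(\mu+1/2)}(s'(r)),\qquad
\nu=\begin{cases}\kappa-\mu-1/2&\text{on }\Sp^d,\\ i\kappa-\mu-1/2&\text{on }\Hy^d.\end{cases}
\end{equation}

Let $n_l^D$ and $n_l^N$ be the numbers of eigenvalues $\le\lambda$ of the radial Dirichlet and Neumann problems with index $l$. Write $y=s^{-(d-1)/2}u$. We use two standard facts of Sturm's oscillation theory (cf. \cite{Zettl}).
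\begin{itemize}
\item $n_l^D$ is the number of zeros of $u$ in $(0,R]$.
\item $n_l^N\ge n_l^D$, and $n_l^N=n_l^D+1$ if $y(R)\ne0$ and $y(R)y'(R)\le0$.
\end{itemize}
If $\mu\ge\kappa$ on the sphere, the hypergeometric series in \eqref{reg} has positive coefficients, so $u$ has no zeros in $(0,R]$. We call $(\kappa,\mu)$ \emph{admissible} if $\kappa>0$, $\mu\ge0$ and, on the sphere, $\mu<\kappa$.

\subsection{A complex solution}
For $a>0$, set
\[
\chi(a)=\frac{\Gamma(a+3/4)^2}{a\,\Gamma(a+1/4)^2}.
\]
The lower bound in the next lemma is classical \cite{Watson59}.

\begin{lemma}\label{lemgamma}
For $a>0$, we have $1<\chi(a)<1+1/(16a^2)$.
\end{lemma}
\begin{proof}
The functional equation of $\Gamma$ gives
\[
\chi(a)\chi(a+1/2)=1+\frac1{16a(a+1/2)}.
\]
The right side decreases, so $\chi(a+1)<\chi(a)$. Since $\chi(a)\to1$ as $a\to\infty$, we get $\chi>1$. The identity then gives the upper bound.
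\end{proof}

\begin{defn}\label{defw}
For admissible $(\kappa,\mu)$, let $w$ be the following solution of \eqref{ode}.
\begin{itemize}
\item[(i)] On the sphere, put $a_\pm=(\kappa\pm\mu)/2$ and $p=2\{a_-a_+\chi(a_-)\chi(a_+)\}^{1/2}$, and require
\[
w(\pi/2)=p^{-1/2}e^{i\pi(a_-+1/4)},\qquad w'(\pi/2)=ip\,w(\pi/2).
\]
\item[(ii)] In hyperbolic space, put $\eta=\im\{\log\Gamma(1+i\kappa)-\log\Gamma(\mu+\frac12+i\kappa)\}$, where $\log\Gamma$ is analytic in the right half-plane and real on the positive axis, and require
\[
w=\kappa^{-1/2}e^{i(\kappa r+\eta)}+o(1),\qquad w'=i\kappa w+o(1),\qquad r\to\infty .
\]
\end{itemize}
\end{defn}
In (ii), $w$ is the Jost solution, which exists because $s^{-2}$ is integrable at infinity. Its Volterra equation shows that $e^{-i\kappa r}w(r)$ depends continuously on $(\kappa,\mu)$, uniformly for $r$ bounded away from zero.

\begin{prop}\label{propw}
We have $\im(\bar ww')=1$, and $\im w$ is a positive multiple of the function $u$ in \eqref{reg}.
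\end{prop}
\begin{proof}
The Wronskian $\im(\bar ww')$ is constant, and equals $1$ at $r_*$.

On the sphere, let $G=\GG_\nu^{(\mu+1/2)}$, where $\nu>-1/2$. As in \cite[Section 2]{LWL}, Gauss's value of ${}_2F_1$ at $1/2$ and the differentiation formula \cite[(15.4.28), (15.5.1)]{NIST}, together with the reflection formula, give
\[
G(0)=\frac{\Gamma(\mu+1)\Gamma(a_-+\frac14)}{\sqrt\pi\,\Gamma(a_++\frac34)}\cos\frac{\pi\nu}2,\qquad
G'(0)=\frac{2\Gamma(\mu+1)\Gamma(a_-+\frac34)}{\sqrt\pi\,\Gamma(a_++\frac14)}\sin\frac{\pi\nu}2 .
\]
Thus $(u,u')$ at $\pi/2$ is a positive multiple of $(\cos\frac{\pi\nu}2,-p\sin\frac{\pi\nu}2)$. The same holds for $\im w$, since $a_-+\frac14=\frac{\nu+1}2$.

In hyperbolic space, the connection formula \cite[(15.8.2)]{NIST} and the duplication formula give, as $r\to\infty$,
\[
u(r)=C\operatorname{Re}\Big\{\frac{\Gamma(i\kappa)\,e^{i\kappa r}}{\Gamma(\mu+\frac12+i\kappa)}\Big\}+o(1)=C'\sin(\kappa r+\eta)+o(1),
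\]
with $C,C'>0$. A solution of \eqref{ode} that tends to zero at infinity vanishes identically, so the claim follows.
\end{proof}

\subsection{A uniform upper bound}
All later estimates depend on the following theorem.

\begin{theorem}\label{thmbound}
For admissible $(\kappa,\mu)$, we have
\begin{equation}\label{bound}
\sqrt{q_+(r)}\,|w(r)|^2\le1,\qquad 0<r<r_* .
\end{equation}
\end{theorem}
\begin{proof}
We work on the interval where $q>0$, whose right endpoint is $r_*$. Fix $\varphi\in\mathbb R$ and put $Z=q^{1/4}\im(e^{i\varphi}w)$. It suffices to show $Z^2\le1$, because $\varphi$ is arbitrary.

\smallskip
\underline{\sc Step 1}: Transform the equation. Let $d\xi=\sqrt q\,dr$ and $v=s^{-2}$. Liouville's transformation takes \eqref{ode} to
\[
Z_{\xi\xi}+(1+\delta)Z=0,\qquad
\delta=\frac v{4q}-\frac{q''}{4q^2}+\frac{5(q')^2}{16q^3}
=\frac v{4q}+\frac{\mu^2v''}{4q^2}+\frac{5\mu^4(v')^2}{16q^3}.
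\]
We have $(v')^2=4v^2(v-\epsilon)$ and $v''=2v(3v-2\epsilon)$, with $v\ge1$ on the sphere. Both quantities are therefore nonnegative and increasing in $v$. As $r$ increases, $v$ decreases and $q$ does not decrease. Hence $\delta$ is positive and decreasing.

\smallskip
\underline{\sc Step 2}: Introduce the auxiliary function $H=Z^2+Z_\xi^2/(1+\delta)$. By Step 1,
\[
H_\xi=-\frac{\delta_\xi}{(1+\delta)^2}Z_\xi^2\ge0,\qquad\text{so}\qquad Z^2\le H\le\lim_{r\to r_*}H .
\]

\underline{\sc Step 3}: Evaluate the limit. In hyperbolic space, $q\to\kappa^2$, $q'\to0$ and $\delta\to0$, so $H\to1$. On the sphere, at $r=\pi/2$ we have
\[
q=4a_-a_+,\qquad q'=0,\qquad \delta=\frac1{4q}+\frac{\mu^2}{2q^2}=\frac1{32a_-^2}+\frac1{32a_+^2}.
\]
With $\vartheta=\varphi+\pi(a_-+1/4)$, Definition \ref{defw} gives
\[
H(\pi/2)=\frac{\sqrt q}p\sin^2\vartheta+\frac p{(1+\delta)\sqrt q}\cos^2\vartheta .
\]
By Lemma \ref{lemgamma},
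\[
1<\frac p{\sqrt q}=\sqrt{\chi(a_-)\chi(a_+)}\le\frac{\chi(a_-)+\chi(a_+)}2<1+\delta .
\]
Thus $H(\pi/2)\le1$.
\end{proof}

\begin{rem}
The proof follows that of the uniform bounds in \cite[Section 2]{LWL}, with two changes. The auxiliary function is formed in the Liouville variable, and it is applied to all the solutions $\im(e^{i\varphi}w)$ at once. The Euclidean analogue of \eqref{bound} is the classical inequality $\sqrt{x^2-\mu^2}\,(J_\mu^2+Y_\mu^2)(x)\le2/\pi$ \cite[\S13.74]{WatsonBook}. For related results on Gegenbauer functions and Jacobi polynomials, see \cite{Durand,Krasikov,BaiLi}.
\end{rem}

\section{Phase functions and counting formulas}\label{secP}

We now turn Theorem \ref{thmbound} into bounds for $n_l^D$ and $n_l^N$.

\subsection{The action and its inverse}
Denote
\begin{equation}\label{action}
g(\mu)=\frac1\pi\int_0^R\Big(\kappa^2-\frac{\mu^2}{s(r)^2}\Big)_+^{1/2}dr,\qquad b=\kappa s(R),\quad c=s'(R),\quad Y=\frac{\kappa R}\pi .
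\end{equation}
Then $g(0)=Y$, and $g(\mu)=0$ for $\mu\ge b$. Let $f:[0,Y]\to[0,b]$ be the inverse of $g$, extended by zero to $[0,\infty)$.

\begin{lemma}\label{lemaction}
For $0<\mu<b$, we have
\begin{equation}\label{gprime}
g'(\mu)=-\frac{1-\psi(\mu)}2,\qquad \psi(\mu):=\frac2\pi\arctan\frac{c\mu}{\sqrt{b^2-\mu^2}} .
\end{equation}
The function $f$ is convex on $[0,\infty)$, satisfies $f'\le-2$ on $(0,Y)$, and
\begin{equation}\label{volume}
\frac2{(d-1)!}\int_0^\infty f(t)^{d-1}dt=C_d|B_R|\kappa^d .
\end{equation}
\end{lemma}
\begin{proof}
Differentiate \eqref{action} under the integral sign, and note that
\[
\frac d{dr}\arctan\frac{\mu s'}{\sqrt{\kappa^2s^2-\mu^2}}=-\frac\mu{s^2\sqrt q}.
\]
This gives \eqref{gprime}. Since $\psi$ is nondecreasing with values in $[0,1)$, the function $g$ is convex and $-1/2\le g'<0$ on $(0,b)$. The first two claims about $f$ follow. By Fubini's theorem, the left side of \eqref{volume} equals
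\[
\frac2{(d-2)!}\int_0^b\mu^{d-2}g(\mu)\,d\mu=\frac{2\kappa^d}{\pi(d-2)!}\int_0^1x^{d-2}\sqrt{1-x^2}\,dx\int_0^Rs^{d-1}dr .
\]
The Beta integral and the duplication formula reduce this to
\[
\frac{\kappa^d}{2^{d-1}\Gamma(d/2)\Gamma(d/2+1)}\int_0^Rs^{d-1}dr=C_d|B_R|\kappa^d. \qedhere
\]
\end{proof}

\subsection{Counting formulas}
\begin{theorem}\label{thmcount}
For $B_R\subset\Hy^d$, and for $B_R\subset\Sp^d$ with $R\le\pi/2$, we have
\begin{equation}\label{countD}
n_l^D\le\big\lfloor g(\mu_l)+\tfrac14\big\rfloor,\qquad l\ge0.
\end{equation}
For $B_R\subset\Sp^2$ with $R\le\pi/2$, we also have
\begin{equation}\label{countN}
n_l^N\ge\big\lfloor g(l)+\tfrac34\big\rfloor,\qquad l\ge0.
\end{equation}
\end{theorem}
\begin{proof}
Let $\mu=\mu_l$. If $(\kappa,\mu)$ is not admissible, then $n_l^D=0$ and $g(\mu)=0$, and there is nothing to prove. Otherwise, let $\Theta$ be the continuous argument of $w$, normalised by
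\[
\Theta(\pi/2)=\pi(a_-+1/4)\ \text{ on }\Sp^d,\qquad \Theta(r)=\kappa r+\eta+o(1)\ \text{ on }\Hy^d .
\]
By Proposition \ref{propw} and Theorem \ref{thmbound},
\begin{equation}\label{thetaprime}
\Theta'=|w|^{-2}\ge\sqrt{q_+}.
\end{equation}

\underline{\sc Step 1}: Show that $n_l^D=\lfloor\Theta(R)/\pi\rfloor$. Join $(\kappa,\mu)$ to $(1,1/2)$ by a segment of admissible pairs. By \eqref{reg}, there is $r_0<\min\{R,1\}$ such that $u>0$ on $(0,r_0]$ for all pairs on the segment. Then $\Theta(r_0)$ varies continuously along the segment and avoids $\pi\mathbb Z$. At $(1,1/2)$ we have $w=e^{ir}$ and $\Theta=r$ in both geometries. Hence $0<\Theta(r_0)<\pi$ throughout. The zeros of $u$ are the points where the increasing function $\Theta$ lies in $\pi\mathbb Z$, which proves the claim.

\smallskip
\underline{\sc Step 2}: Prove \eqref{countD}. Put $S(r)=\int_0^r\sqrt{q_+}$, so that $S(R)=\pi g(\mu)$. By \eqref{thetaprime}, $\Theta-S$ is nondecreasing. It is thus enough to show that its limit at $r_*$ is at most $\pi/4$.

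On the sphere, \eqref{gprime} with $R=\pi/2$ gives $S(\pi/2)=\pi a_-$. The limit is exactly $\pi/4$.

In hyperbolic space, put $A(x)=\pi/2-\arctan(x/\kappa)$. Letting $R\to\infty$ in \eqref{gprime} shows that $S(r)-\kappa r\to-\int_0^\mu A$. The limit of $\Theta-S$ is therefore $\eta+\int_0^\mu A$. Gauss's product formula for $\Gamma$ gives
\[
\eta=\lim_{n\to\infty}\Big\{\sum_{j=0}^{n-1}A\big(\mu+j+\tfrac12\big)-\sum_{j=1}^nA(j)\Big\}.
\]
The function $A$ is positive and convex on $[0,\infty)$, with $A(0)=\pi/2$ and $A(\infty)=0$. By the midpoint and trapezoidal inequalities, the first sum is at most $\int_\mu^{\mu+n}A$ and the second is at least $\int_0^nA-\pi/4$. Hence $\eta+\int_0^\mu A\le\pi/4$.

\smallskip
\underline{\sc Step 3}: Prove \eqref{countN}. Now $d=2$ and $\mu=l$. We may assume $g(l)>0$, so that $q>0$ on $[R,\pi/2]$. Put $W=s^{-1/2}w$ and $V=sW'$. From \eqref{ode} and Proposition \ref{propw},
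\[
V'=-s\big(q-\tfrac14\big)W,\qquad \im(\bar WV)=1 .
\]
Let $\Phi$ be the argument of $V$ with $0<\Phi-\Theta<\pi$. By \eqref{bound}, $|V|^2\ge|W|^{-2}\ge s\sqrt q$. Thus
\[
\Phi'=\frac{s(q-1/4)}{|V|^2}\le\sqrt q\quad\text{on }[R,\pi/2].
\]
At the equator $V=ipW$, so $\Phi=\Theta+\pi/2=S+3\pi/4$ there. Integrating backwards gives $\Phi(R)\ge\pi g(l)+3\pi/4$.

It remains to check that $\Phi(R)\ge k\pi$ implies $n_l^N\ge k$, for an integer $k\ge1$. If $\Theta(R)\ge k\pi$, then $n_l^N\ge n_l^D\ge k$. Otherwise,
\[
(k-1)\pi<\Theta(R)<k\pi\le\Phi(R)<(k+1)\pi .
\]
In this case $y=\im W$ satisfies $y(R)\neq0$ and $y(R)y'(R)\le0$, so $n_l^N=n_l^D+1=k$.
\end{proof}

\section{P\'olya's inequality for the Dirichlet problem}\label{secD}

By \eqref{countD}, $\cN^D(\lambda)\le\sum_{k\ge1}D_k$, where $D_k$ is the total dimension of the spaces of spherical harmonics whose degree $l$ satisfies $g(\mu_l)\ge k-1/4$. We compare each $D_k$ with an integral of $f^{d-1}$ over a unit interval.

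\subsection{Balls in all dimensions}
\begin{theorem}\label{thmD}
Let $d\ge2$ and $\lambda\ge0$. For every geodesic ball $B_R\subset\Hy^d$,
\[
\cN^D(\lambda)\le C_d|B_R|\big(\lambda-(d-1)^2/4\big)_+^{d/2}.
\]
For $B_R\subset\Sp^d$ with $R\le\pi/2$, the same bound holds with $\lambda+(d-1)^2/4$ in the bracket.
\end{theorem}
\begin{proof}
Suppose $D_k>0$, and let $L$ be the largest degree counted in $D_k$. Then $k-1/4\le Y$ and $\mu_L\le f(k-1/4)$. Since $f'\le-2$,
\[
f(k-\tfrac12)\ge f(k-\tfrac14)+\tfrac12\ge L+\tfrac{d-1}2 .
\]
The dimension formula for spherical harmonics and the arithmetic--geometric mean inequality give
\[
D_k=\frac{2L+d-1}{(d-1)!}\prod_{j=1}^{d-2}(L+j)\le\frac2{(d-1)!}\Big(L+\frac{d-1}2\Big)^{d-1}.
\]
As $f^{d-1}$ is convex, we obtain
\begin{equation}\label{row}
D_k\le\frac2{(d-1)!}\int_{k-1}^kf(t)^{d-1}dt .
\end{equation}
Summing over $k$ and using \eqref{volume} and \eqref{kappa} completes the proof.
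\end{proof}

The lattice inequality used here is due to \cite{FLPS}. We have proved it row by row because this form is needed next.

\subsection{Caps on the two-dimensional sphere}
On $\Sp^2$, denote the Weyl term by
\[
\Lambda=\frac{|B_R|}{4\pi}\lambda=\frac{1-c}2\,\lambda,\qquad c=\cos R .
\]
Since $\kappa^2=\lambda+1/4$, identity \eqref{volume} becomes
\begin{equation}\label{area2}
2\int_0^\infty f=\kappa^2\sin^2\frac R2=\Lambda+\frac{1-c}8 .
\end{equation}
Thus Theorem \ref{thmD} misses P\'olya's inequality by at most $1/8$. This amount can be recovered from the last row.

\begin{theorem}\label{thmD2}
Let $B_R\subset\Sp^2$ with $R\le\pi/2$. Then
\[
\lambda_k^D\ge\frac{4\pi}{|B_R|}\Big(k+\frac{\cos R}8\Big)\ge\frac{4\pi k}{|B_R|},\qquad k\ge1 .
\]
\end{theorem}
\begin{proof}
Suppose $\cN^D(\lambda)\ge1$, and let $K\ge1$ be the largest integer with $t_0:=K-1/4\le Y$. Then $D_k=0$ for $k>K$, and $D_K=2L+1$ with $L=\lfloor f(t_0)\rfloor$. Write the left derivative of $f$ at $t_0$ as $-(2+4z)$, where $z\ge0$. By convexity,
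\[
f(t)\ge\big(L+(2+4z)(t_0-t)\big)_+,\qquad t\ge0 .
\]
Integration gives
\[
2\int_{K-1}^\infty f\ge\frac{(L+\frac32+3z)^2}{2+4z}=2L+1+\frac{(L-\frac12-z)^2}{2+4z}+2z .
\]
The last two terms add up to at least $1/8$. This is clear if $z\ge1/16$. If $z<1/16$, then $|L-\frac12-z|\ge\frac12-z$ because $L$ is an integer, and
\[
(\tfrac12-z)^2+2z(2+4z)\ge\tfrac14+3z\ge\tfrac18(2+4z).
\]
Using \eqref{row} for $k<K$, and then \eqref{area2}, we find
\[
\cN^D(\lambda)\le2\int_0^\infty f-\frac18=\Lambda-\frac c8 .
\]
Now take $\lambda=\lambda_k^D$.
\end{proof}

\section{P\'olya's inequality for the Neumann problem}\label{secN}

In this section $B_R\subset\Sp^2$, and we keep the notation $\Lambda$ and $c=\cos R$.

\begin{theorem}\label{thmN}
If $R\le\pi/2$, then $\cN^N(\lambda)\ge\Lambda$ for all $\lambda\ge0$. Equivalently,
\[
\lambda_{k+1}^N\le\frac{4\pi k}{|B_R|},\qquad k\ge0 .
\]
\end{theorem}

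We treat the ranges $Y<2$ and $Y\ge2$ separately, where $Y$ is defined in \eqref{action}.

\subsection{Low frequencies}
Let $\mathcal L_ly=-s^{-1}(sy')'+l^2s^{-2}y$ be the radial operator. For $0<R<\pi$, put
\[
x=\cos r,\qquad\beta=1-c-c^2,\qquad X=x+\beta,\qquad \phi=X\tan(r/2).
\]
On $[0,R]$ we have $X\ge1-c^2>0$ and $s\phi'/\phi=1-(1-x^2)/X$. In particular, $\phi'(R)=0$. Differentiating once more gives
\begin{equation}\label{trial}
\frac{\mathcal L_l(\phi^l)}{\phi^l}=2l\,\frac{1+x}X+l(l-1)\,\frac{2X-1+x^2}{X^2}.
\end{equation}

\begin{lemma}\label{lemtrial}
If $R\le\pi/2$ and $\Lambda\ge l(l+1)/2$, then $n_l^N\ge1$.
\end{lemma}
\begin{proof}
Here $-1<\beta\le1$. Thus $(1+x)/X$ is nonincreasing in $x\in[c,1]$, and is at most its value $1/(1-c)$ at $x=c$. Moreover,
\[
2X^2-(1+\beta)(2X-1+x^2)=(1-\beta)(1-x)^2\ge0 .
\]
Hence the last fraction in \eqref{trial} is at most
\[
\frac2{1+\beta}=\frac2{(1-c)(2+c)}\le\frac1{1-c}.
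\]
As $\phi'(R)=0$, the Rayleigh quotient of $\phi^l$ is at most $l(l+1)/(1-c)\le\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN} for $Y<2$]
By \eqref{area2}, $\Lambda<\kappa^2R^2/4=\pi^2Y^2/4$. Thus $\Lambda<10$ and $Y>2\sqrt\Lambda/\pi$. We have $\cN^N=n_0^N+2\sum_{l\ge1}n_l^N$.

Lemma \ref{lemtrial} supplies one eigenvalue for $l=0,1,2,3$ as soon as $\Lambda\ge0,1,3,6$, respectively. If $\Lambda\ge5$, then $g(0)=Y>5/4$, so $n_0^N\ge2$ by \eqref{countN}. If $\Lambda\ge8$, then $g(1)\ge Y-1/2>5/4$, so $n_1^N\ge2$. This gives the following lower bounds:
\[
\begin{array}{c|cccccc}
\Lambda&[0,1)&[1,3)&[3,5)&[5,6)&[6,8)&[8,10)\\ \hline
\cN^N(\lambda)\ge&1&3&5&6&8&10
\end{array}
\]
In each case $\cN^N(\lambda)>\Lambda$.
\end{proof}

\subsection{High frequencies}
We measure the deviation of $f$ from the straight line that corresponds to the hemisphere. For $0<t\le Y$, define
\[
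\Psi(t)=f(t)-2(Y-t)=\int_0^{f(t)}\psi(\mu)\,d\mu,\qquad
\sigma(t)=-\Psi'(t)=\frac{2\psi(f(t))}{1-\psi(f(t))},
\]
where we used \eqref{gprime}. Extend both functions by zero for $t>Y$. Then $\sigma$ is continuous, nonnegative, nonincreasing and integrable on $(0,\infty)$. Denote $\Psi_0=b-2Y=\Psi(0^+)$ and $\Psi_1=\Psi(1/4)$.

\begin{lemma}\label{lemPsi}
For $R\le\pi/2$ and $Y\ge2$, we have
\[
\Psi_0\le\frac{4cY}\pi,\qquad \Psi_1\ge\frac{c(2Y-1)}\pi,\qquad -\sigma'\ge\frac{8c}{\pi^2Y}\ \text{ on }(0,Y).
\]
\end{lemma}
\begin{proof}
Since $b/Y=\pi\sin R/R$, the first inequality says that
\[
h(R):=R(\pi+2\cos R)-\frac{\pi^2}2\sin R\ge0 .
\]
We have $h(0)=h(\pi/2)=h'(\pi/2)=0$ and $h''(R)=(\pi^2/2-4)\sin R-2R\cos R$. As $\tan R/R$ is increasing, there is $R_0$ such that $h$ is concave on $[0,R_0]$ and convex on $[R_0,\pi/2]$. It follows that $h\ge0$, first on the second interval and then on the first.

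Next, \eqref{gprime} gives
\[
\psi'(\mu)=\frac{2cb^2}{\pi\sqrt{b^2-\mu^2}\,\big(b^2-(1-c^2)\mu^2\big)}\ge\frac{2c}{\pi b}.
\]
Hence $-\sigma'=4\psi'(f)/(1-\psi(f))^3\ge8c/(\pi b)$. The third inequality follows from $b\le\pi Y$.

The bound on $\psi'$ also gives $\Psi_1\ge cf(1/4)^2/(\pi b)$. Here $b\le2Y(1+2c/\pi)$ by the first inequality, and
\[
f(\tfrac14)^2=\big(2Y+\Psi_1-\tfrac12\big)^2\ge2Y(2Y-1+2\Psi_1).
\]
Thus $(1+2c/\pi)\Psi_1\ge(c/\pi)(2Y-1+2\Psi_1)$, which is the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN} for $Y\ge2$]
Write $Y=K+\tau$ with $K=\lfloor Y\rfloor$. By \eqref{countN},
\[
\cN^N(\lambda)\ge\sum_{k=0}^KM_k,\qquad
M_k=\begin{cases}2\lfloor f(k+\frac14)\rfloor+1,&k+\frac14\le Y,\\ 0,&k+\frac14>Y.\end{cases}
\]
Let $\omega$ be the $1$-periodic function with $\omega(t)=2(1-t)$ on $(1/4,5/4)$.

\smallskip
\underline{\sc Step 1}: The complete rows. For $k<K$, we have $M_k>2f(k+\frac14)-1$. Integrating by parts on each side of $k+1/4$, with $f'=-2-\sigma$, gives
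\begin{equation}\label{fullrow}
M_k-2\int_k^{k+1}f\ge2f(k+\tfrac14)-1-2\int_k^{k+1}f=\int_k^{k+1}\omega\sigma .
\end{equation}

\underline{\sc Step 2}: The last row. With $P=\Psi(K+1/4)$, we claim that
\begin{equation}\label{toprow}
M_K-2\int_K^Yf\ge-\frac18+\int_K^{K+1/4}\omega\sigma+\frac P2 .
\end{equation}
If $\tau<1/4$, then $M_K=P=0$ and $2\int_K^Yf=2\tau^2-\int_K^Y\omega\sigma$, so \eqref{toprow} holds.

If $\tau\ge1/4$, put $F=f(K+1/4)=2(\tau-1/4)+P$. Integration by parts and the convexity of $f$ give, respectively,
\[
2\int_K^{K+1/4}f=\frac F2+\frac18-\int_K^{K+1/4}\omega\sigma,\qquad
2\int_{K+1/4}^Yf\le F\Big(\tau-\frac14\Big)=\frac{F(F-P)}2 .
\]
It therefore suffices to show that
\begin{equation}\label{elementary}
2\lfloor F\rfloor+1-\frac{F+F^2}2\ge\frac{(1-F)P}2 .
\end{equation}
Convexity also gives $F\le\frac34\,b/Y\le3\pi/4<2.4$. For $1\le F<2.4$, the left side of \eqref{elementary} is positive and the right side is not. For $F<1$, the left side is at least $1-F$, while $P\le F<1$. This proves \eqref{toprow}.

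\smallskip
\underline{\sc Step 3}: Summation. Adding \eqref{fullrow} and \eqref{toprow}, and using \eqref{area2}, we obtain
\begin{equation}\label{total}
\cN^N(\lambda)-\Lambda\ge-\frac c8+\int_0^{K+1/4}\omega\sigma+\frac P2 .
\end{equation}
Since $\sigma$ is nonincreasing, Chebyshev's integral inequality gives
\[
\int_0^{1/4}\omega\sigma=-\int_0^{1/4}2t\,\sigma(t)\,dt\ge-\frac14\int_0^{1/4}\sigma=-\frac{\Psi_0-\Psi_1}4 .
\]
On $J_k=(k+1/4,k+5/4)$, for $0\le k<K$, integration by parts gives
\[
\int_{J_k}\omega\sigma=\frac12\int_{J_k}\sigma-\int_0^1t(1-t)\,\sigma'(k+\tfrac14+t)\,dt .
\]
The first terms on the right add up to $(\Psi_1-P)/2$. The second terms, taken with their minus sign, are nonnegative. For $k=0$ the second term is at least $4c/(3\pi^2Y)$, by Lemma \ref{lemPsi}. Inserting these bounds into \eqref{total}, and using the lemma again, we arrive at
\[
\cN^N(\lambda)-\Lambda\ge\frac34\Psi_1-\frac14\Psi_0+\frac{4c}{3\pi^2Y}-\frac c8
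\ge c\,\Big\{\frac{2Y-3}{4\pi}+\frac4{3\pi^2Y}-\frac18\Big\}.
\]
The expression in braces is increasing for $Y\ge2$. At $Y=2$ it equals $\frac1{4\pi}+\frac2{3\pi^2}-\frac18>0.02$. This completes the proof.
\end{proof}

\begin{rem}
As $R\to0$, the eigenvalues of $B_R$ multiplied by $R^2$ tend to those of the Euclidean unit disc. Theorems \ref{thmD2} and \ref{thmN} thus contain both inequalities of \cite{FLPS} for the disc, and the Neumann one is obtained here without a computer.
\end{rem}

\section{Caps larger than a hemisphere}\label{secF}

\subsection{Sharpness of the range of radii}
Beyond the hemisphere, both inequalities fail already for $k=1$. The following statement is close to the scaling inequalities in \cite{LL}, and we include a direct proof.

\begin{theorem}\label{thmfail}
Let $B_R\subset\Sp^2$ with $\pi/2<R<\pi$. Then $\lambda_1^D<4\pi/|B_R|<\lambda_2^N$.
\end{theorem}
\begin{proof}
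Now $-1<c<0$ and $4\pi/|B_R|=2/(1-c)$. The Dirichlet trial function $\cos r-c$ has Rayleigh quotient
\[
\frac{\int_c^1(1-x^2)\,dx}{\int_c^1(x-c)^2\,dx}=\frac{2+c}{1-c}<\frac2{1-c}.
\]

For the Neumann problem, note that $\beta>1$. Hence $(1+x)/X$ is increasing in $x$, and \eqref{trial} gives $\mathcal L_1\phi>2\phi/(1-c)$ on $(0,R)$. Multiply by the positive first Neumann eigenfunction of $\mathcal L_1$ and integrate against $s\,dr$. Since $\phi'(R)=0$, the corresponding eigenvalue $\lambda_*$ exceeds $2/(1-c)$.

The eigenvalues with $l\ge2$ are larger than $\lambda_*$. If $y$ is a nonconstant Neumann eigenfunction of $\mathcal L_0$, then $y'$ is a Dirichlet eigenfunction of $\mathcal L_1$ with the same eigenvalue, which is therefore at least $\lambda_*$. Thus $\lambda_2^N=\lambda_*$.
\end{proof}

\subsection{Concluding remarks}
Theorems \ref{thmD2}, \ref{thmN} and \ref{thmfail} settle P\'olya's conjecture for all geodesic discs on $\Sp^2$. Theorem \ref{thmD} settles the Dirichlet conjecture for all hyperbolic balls. By Dirichlet--Neumann bracketing, the valid inequalities pass to any Lipschitz domain whose congruent copies tile one of these balls, such as a sector of angle $2\pi/n$.

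We have not treated the Neumann problem in hyperbolic space, or on $\Sp^d$ with $d\ge3$. Step 3 in the proof of Theorem \ref{thmcount} uses the exact value of the phase at the equator of $\Sp^2$, and a substitute for it would be needed there. Nor have we determined which caps in $\Sp^d$, $d\ge3$, satisfy the Dirichlet inequality without a shift. By \cite{FMS}, the hemisphere is not among them.

\end{document}
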